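\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ser}{Ser}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Kmu}{K_0^{\hat\mu}(\Var_F)}
\newcommand{\qn}[1]{\langle #1\rangle}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

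\title[Projective Spaces Are Zero Divisors]{Projective Spaces Are Zero Divisors in the Grothendieck Ring of Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the class of every projective space of positive dimension is a zero divisor in the Grothendieck ring of varieties over $\CC(t)$, and over any other field with a discrete valuation of residue characteristic zero, even after $\LL$ is inverted. More precisely, for each prime $\ell$ there is a class of order $\ell$ which is fixed by multiplication by $\LL$. The same holds in the monodromic Grothendieck ring of complex varieties. These classes are detected by a new motivic measure, given by a fixed-point formula which holds modulo $(\LL-1)^3$ because of a congruence for Dedekind sums. We give applications to the cancellation of projective spaces and to motivic Serre invariants.
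\end{abstract}

\maketitle

\section{Introduction}

All fields in this paper have characteristic zero. For a field $k$, write $K_0(\Var_k)$ for the Grothendieck ring of $k$-varieties, $\LL$ for the class of the affine line, and $\MM_k=K_0(\Var_k)[\LL^{-1}]$.

Identities in this ring tend to come with extra factors which one would like to cancel. Poonen \cite{Poo} showed that $K_0(\Var_k)$ is not a domain, and Borisov \cite{Bor} that $\LL$ cannot be cancelled. Becerra and Lupercio \cite{BL}, building on work of Ganz \cite{Gan}, recently showed that no integer $n\geq2$ can be cancelled.

The factors which matter most in birational geometry are the classes $[\PP^n]=1+\LL+\dots+\LL^n$. They are the denominators of motivic integration. If $Z\to X$ is a birational morphism of smooth projective varieties whose relative canonical divisor $\sum a_iE_i$ has simple normal crossings, the change of variables formula reads
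\[
[X]=\sum_J [E_J^\circ]\prod_{i\in J}\frac{1}{[\PP^{a_i}]}.
\]
By weak factorization, this identity holds as soon as the classes $[\PP^n]$ are inverted. If they could be cancelled, Kontsevich's theorem that $K$-equivalent varieties have the same class would therefore hold in $K_0(\Var_k)$ itself, with no completion. We know of no earlier example, over any field, of a nonzero class killed by some $[\PP^n]$. Our main result provides one for every $n$.

\begin{thm}\label{main}
Let $k$ be a field admitting a discrete valuation with residue field of characteristic zero. For every prime $\ell$ there is a class $\alpha\in K_0(\Var_k)$, nonzero in $\MM_k$, such that
\[
\ell\cdot\alpha=0\qquad\text{and}\qquad\LL\cdot\alpha=\alpha.
\]
Consequently, if $f$ is an integer polynomial with $f(1)\neq\pm1$, then $f(\LL)$ is a zero divisor in $K_0(\Var_k)$ and in $\MM_k$. In particular, $[\PP^n]$ is a zero divisor for every $n\geq1$.
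\end{thm}

The theorem applies to $\CC(t)$, to $\CC((t))$, and to every finitely generated field which is not a number field. Besides projective spaces, it covers all Grassmannians, flag varieties and smooth projective toric varieties which are split and of positive dimension.

Our proof needs the valuation. We do not settle the question for $K_0(\Var_k)$ when $k$ is algebraically closed or a number field, and we do not decide whether $K$-equivalent varieties have equal classes. Over $\CC$, we do obtain the result for the relative and monodromic rings, where motivic integrals over a base and motivic zeta functions take their values \cite{DL}.

\begin{thm}\label{variants}
The conclusions of Theorem \ref{main} also hold in the following rings and in their localizations at $\LL$:
\begin{enumerate}
\item the monodromic Grothendieck ring $\Kmu$, for any algebraically closed field $F$;
\item the relative Grothendieck ring $K_0(\Var_Z)$, for any variety $Z$ of positive dimension.
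\end{enumerate}
\end{thm}

We now describe a geometric consequence and the two ingredients of the proof.

\subsection{Cancellation}
Burke \cite{Bur} proved that the graded Grothendieck ring is a quadratic extension of its subring spanned by smooth proper varieties. The classes $[\PP^n]$ lie in this subring, and this turns $\alpha$ into a pair of connected varieties.

\begin{thm}\label{cancel}
Let $k$ be as in Theorem \ref{main} and let $n\geq1$. There are rational smooth projective $k$-varieties $X$ and $Y$ of the same dimension with
\[
[X\times\PP^n]=[Y\times\PP^n]\ \text{ in }K_0(\Var_k),\qquad [X]\neq[Y]\ \text{ in }\MM_k.
\]
\end{thm}

\subsection{A Fixed-Point Measure}
The main difficulty is to show that $\alpha$ is nonzero. Any $\ZZ[\LL]$-linear map kills $\alpha$ if its target is torsion-free, or if $\LL-1$ acts injectively on its target. This rules out stable birational types \cite{LL}, Hodge polynomials, the integral cohomological invariants of \cite{Eke} and \cite{BL}, and everything that factors through the ring of stacks or the completion. Our class is also divisible by $(\LL-1)^2$, which rules out measures sending $\LL$ to $1$. We therefore construct a new measure.

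Let $F$ be algebraically closed and let $K=F((t))$. For a prime $p\geq5$, set
\[
m=\frac{p^2-1}{12},\qquad R_p=\frac{\ZZ[1/p][\LL]}{\big(m(\LL-1)^2,\ (\LL-1)^3\big)}.
\]

\begin{thm}\label{measure}
There is a $\ZZ[\LL]$-linear map
\[
\Theta_p\colon K_0(\Var_K)\to K_0(\Var_F)\otimes_{\ZZ[\LL]}R_p
\]
with the following properties.
\begin{enumerate}
\item $\Theta_p[Y_K]=(p-1)[Y]$ for every smooth projective $F$-variety $Y$.
\item $\Theta_p[X]=0$ if $X$ has a regular projective model over $F[[t]]$ whose special fiber is $p$ times a smooth divisor.
\end{enumerate}
\end{thm}

The map $\Theta_p$ is a weighted sum over the fixed components of the monodromy. The weights are the local terms of the holomorphic Lefschetz formula for the $\chi_y$-genus, with all Chern classes left out. Leaving them out lets us keep the class of each fixed component in $K_0(\Var_F)$. It also destroys the blow-up relation, but the leading error is a sum of terms $(\LL-1)^2/|1-\zeta|^2$, whose traces are divisible by $m$.

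Cotangent sums of this kind are classical \cite{HZ}. The idea of recording fixed components together with their normal characters comes from Kontsevich, Pestun and Tschinkel \cite{KPT}, and torsion killed by $(p^2-1)/24$ occurs in their symbol groups \cite[Theorem 2.8]{KT}.

Properties (1) and (2) are those of the motivic Serre invariant $\Ser$ of \cite{LS,Nic}, up to the factor $p-1$. That invariant is defined modulo $\LL-1$, and Yasuda \cite{Yas} lifted it modulo $(\LL-1)^2$ with rational coefficients. Torsion coefficients are unavoidable at the next order.

\begin{cor}\label{serre}
The map $\Ser\colon K_0(\Var_K)\to K_0(\Var_F)/(\LL-1)$, tensored with $\QQ$, has no $\ZZ[\LL]$-linear lift to $\big(K_0(\Var_F)\otimes\QQ\big)/(\LL-1)^3$.
\end{cor}

\subsection{Tori}
The relations satisfied by $\alpha$ start from an idea of Ganz \cite{Gan}, which we learned from \cite[Section 2]{BL}. Two finite $G$-sets can have isomorphic permutation lattices without being isomorphic. Twisting the corresponding tori by a $G$-torsor then produces a class killed by a polynomial in $\LL$.

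Ganz's polynomial vanishes to high order at $\LL=1$, and it vanishes at other roots of unity as well. We need a double zero at $1$ and no other common zero $\ell$-adically close to $1$. We obtain this in Section \ref{tori} by passing to anisotropic quotients of the tori and by using a tower of subgroups.

\section{Equivariant Grothendieck Groups}

\subsection{Preliminaries}
Varieties need not be connected. Throughout, $F$ is an algebraically closed field and $K=F((t))$. We abbreviate
\[
u=\LL-1,\qquad \qn{n}_z=1+z+\dots+z^{n-1},\qquad \qn{n}=\qn{n}_\LL=[\PP^{n-1}],
\]
with $\qn{0}=0$.

Let $\hat\mu=\varprojlim\mu_n(F)$. An action of $\hat\mu$ is good if it factors through some $\mu_n$ and the variety is covered by stable affine open sets. As in \cite[Section 2.3]{NS}, the ring $\Kmu$ is generated by $F$-varieties with good $\hat\mu$-action. Its relations are the cut-and-paste relations, together with
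\begin{equation}\label{linear}
[X\times V]=[X\times\mathbb{A}^n]
\end{equation}
for each linear representation $V$ of dimension $n$, the action on $\mathbb{A}^n$ being trivial. We use Bittner's presentation in its equivariant form.

\begin{thm}[{\cite[Theorem 3.1 and Section 7]{Bit}}]\label{bittner}
Let $\Gamma$ be a finite group. The group generated by $F$-varieties with good $\Gamma$-action, subject only to the cut-and-paste relations, is presented by the smooth projective $\Gamma$-varieties with the relations $[\emptyset]=0$ and
\[
[\Bl_ZX]-[E]=[X]-[Z].
\]
Here $Z\subset X$ is a smooth $\Gamma$-stable closed subvariety and $E$ is the exceptional divisor.
\end{thm}

\subsection{Motivic Measures}
We need two known measures. The first is the motivic volume, of whose defining formula we use only a special case.

\begin{thm}[{\cite[Theorem 3.1.1]{NS}}]\label{volume}
There is a ring homomorphism
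\[
\Vol\colon K_0(\Var_K)\to\Kmu
\]
which sends $\LL$ to $\LL$ and has the following property. Suppose that $X$ is smooth and proper over $K$, with a regular proper model over $F[[t]]$ whose special fiber is $N$ times a smooth divisor $D$. Then $\Vol[X]=[\widetilde D]$, where $\widetilde D\to D$ is a $\mu_N$-torsor and $\hat\mu$ acts through $\mu_N$.
\end{thm}

The second is a variant of the invariants in \cite{Eke}. Fix a prime $\ell$. For $X$ smooth and projective over $F$, put
\[
\beta(X)=\sum_{i\geq0}\dim H^{2i+1}_{\text{\'et}}(X,\mathbb{F}_\ell)\cdot\LL^i.
\]
By the blow-up and projective bundle formulas and Theorem \ref{bittner}, this extends to a $\ZZ[\LL]$-linear map $\beta\colon K_0(\Var_F)\to\ZZ[\LL]$.

\section{The Fixed-Point Measure}

Fix a prime $p\geq5$.

\subsection{Coefficients}
Let $C\subset F^\times$ be the group of roots of unity of $p$-power order, and let $\mathcal{O}\subset F$ be the subring generated by $C$ and $1/p$. For $\zeta\in C-\{1\}$, set
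\[
\eta_\zeta=\frac{1}{1-\zeta}\in\mathcal{O},\qquad \phi_\zeta=1+u\,\eta_\zeta\in\mathcal{O}[\LL].
\]
Then $\eta_\zeta+\eta_{1/\zeta}=1$ and $\phi_\zeta+\phi_{1/\zeta}=1+\LL$.

\begin{defn}
Let $\mathcal{A}\subset\mathcal{O}[\LL]$ be the subring generated by $\LL$ and all $\phi_\zeta$. Let $I\subset\mathcal{A}$ consist of the elements congruent, modulo $u^3\mathcal{O}[\LL]$, to an integer linear combination of the elements $u^2\eta_\zeta\eta_{1/\zeta}$. We set $\Lambda=\mathcal{A}/I$.
\end{defn}

Every element of $\mathcal{A}$ is congruent to an integer modulo $u\mathcal{O}[\LL]$. Hence $I$ is an ideal of $\mathcal{A}$, and $\Lambda$ is a $\ZZ[\LL]$-algebra.

\begin{lem}\label{key}
Let $(n_\zeta)_{\zeta\in C}$ be non-negative integers with finite sum $n$, and put $\nu_\zeta=\prod_{\xi\neq\zeta}\phi_{\xi/\zeta}^{\,n_\xi}$. Then
\[
\sum_{\zeta\in C}\qn{n_\zeta}\,\nu_\zeta=\qn{n}\quad\text{in }\Lambda.
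\]
\end{lem}

\begin{proof}
Choose a list $z_1,\dots,z_n$ in which each $\zeta$ appears $n_\zeta$ times. For $a\neq b$, define
\[
\eta_{ab}=\begin{cases}
\eta_{z_b/z_a}=z_a/(z_a-z_b)&\text{if }z_a\neq z_b,\\
1&\text{if }z_a=z_b\text{ and }b<a,\\
0&\text{if }z_a=z_b\text{ and }b>a.
\end{cases}
\]
In all cases $\eta_{ab}+\eta_{ba}=1$. In $\mathcal{O}[\LL]$, the sum in the statement equals
\[
\sum_a\prod_{b\neq a}(1+u\,\eta_{ab})\equiv n+\binom n2u+u^2\sum_{a<b<c}\delta_{abc}\pmod{u^3},
\]
where $\delta_{abc}=\eta_{ab}\eta_{ac}+\eta_{ba}\eta_{bc}+\eta_{ca}\eta_{cb}$ is symmetric in its indices.

If $z_a,z_b,z_c$ are distinct, then $\delta_{abc}=1$ by Lagrange interpolation. If they are all equal, then $\delta_{abc}=1$ by inspection. If $z_a=z_b\neq z_c$, put $\zeta=z_c/z_a$. Then
\[
\delta_{abc}=\eta_\zeta(\eta_{ab}+\eta_{ba})+(1-\eta_\zeta)^2=1-\eta_\zeta\eta_{1/\zeta}.
\]
Since $\qn{n}\equiv n+\binom n2u+\binom n3u^2\pmod{u^3}$, the difference of the two sides lies in $I$.
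\end{proof}

\subsection{Construction}
Fix a topological generator $g$ of the pro-$p$ part of $\hat\mu$. Let $X$ be a smooth projective variety with good $\hat\mu$-action. The fixed locus $X^g$ is smooth. Define the weight of a connected component $Y$ of $X^g$ by
\[
w(Y,X)=\prod_{\zeta\neq1}\phi_\zeta^{\,d_\zeta}\in\Lambda,
\]
where $d_\zeta$ is the multiplicity of $\zeta$ as an eigenvalue of $g$ on $T_yX$, for any closed point $y\in Y$.

\begin{prop}\label{psi}
The formula
\[
\Psi[X]=\sum_{Y\in\pi_0(X^g)}[Y]\otimes w(Y,X)
\]
defines a homomorphism of $\ZZ[\LL]$-algebras $\Psi\colon\Kmu\to K_0(\Var_F)\otimes_{\ZZ[\LL]}\Lambda$.
\end{prop}

\begin{proof}
\textit{Step 1: The blow-up relation.} Let $Z\subset X$ be a smooth stable closed subvariety, with blow-up $\widetilde X$ and exceptional divisor $E$. Consider a component $Y$ of $Z^g$. Decompose the restriction of $N_{Z/X}$ to $Y$ into eigenbundles $N_\zeta$ of rank $n_\zeta$. Define $n$ and $\nu_\zeta$ as in Lemma \ref{key}, and write $w_Y=w(Y,Z)$.

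The fixed components of $E$ over $Y$ are the nonempty bundles of lines $\PP(N_\zeta)$. The component $\PP(N_\zeta)$ has class $\qn{n_\zeta}[Y]$, and its weight in $E$ is $w_Y\nu_\zeta$. By Lemma \ref{key},
\begin{equation}\label{side1}
\Psi[E]-\Psi[Z]=\sum_Y[Y]\otimes w_Y\big(\qn{n}-1\big).
\end{equation}

The fixed components of $\widetilde X$ are of two kinds.

First, each component $X'$ of $X^g$ is replaced by its blow-up along $X'\cap Z$, which is empty if $X'\subset Z$. The weight is unchanged. Each $Y\subset X'$ has codimension $n_1$ in $X'$, so it changes the class by $(\qn{n_1}-1)[Y]$. For such $Y$ we have $w(X',X)=w_Y\nu_1$.

Second, there are the components $\PP(N_\zeta)$ with $\zeta\neq1$. The normal bundle of $E$ is tautological, and $g$ acts on it by $\zeta$ along $\PP(N_\zeta)$. So the weight of this component in $\widetilde X$ is $w_Y\nu_\zeta\phi_\zeta$. Altogether,
\begin{equation}\label{side2}
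\Psi[\widetilde X]-\Psi[X]=\sum_Y[Y]\otimes w_Y\Big((\qn{n_1}-1)\nu_1+\sum_{\zeta\neq1}\qn{n_\zeta}\nu_\zeta\phi_\zeta\Big).
\end{equation}

Apply Lemma \ref{key} to $(n_\zeta)$, and again with $n_1$ increased by one. This gives
\[
\sum_{\zeta\neq1}\qn{n_\zeta}\nu_\zeta=\qn{n}-\qn{n_1}\nu_1,\qquad
\sum_{\zeta\neq1}\qn{n_\zeta}\nu_\zeta\phi_{1/\zeta}=\qn{n+1}-\qn{n_1+1}\nu_1.
\]
We have $\phi_\zeta=1+\LL-\phi_{1/\zeta}$, and $(1+\LL)\qn{a}-\qn{a+1}=\qn{a}-1$ for all $a\geq0$. Hence
\[
\sum_{\zeta\neq1}\qn{n_\zeta}\nu_\zeta\phi_\zeta=(\qn{n}-1)-(\qn{n_1}-1)\nu_1,
\]
so \eqref{side1} and \eqref{side2} agree. By Theorem \ref{bittner}, $\Psi$ extends to all varieties with good $\hat\mu$-action and respects the cut-and-paste relations.

\textit{Step 2: Linear actions.} The formula for $\Psi$ is multiplicative on smooth projective varieties, so its extension is multiplicative. If $V$ is a representation of dimension $n$, Lemma \ref{key} gives $\Psi[\PP(V)]=\qn{n}$. Thus
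\[
\Psi[V]=\Psi[\PP(V\oplus F)]-\Psi[\PP(V)]=\LL^n.
\]
It follows that $\Psi$ respects \eqref{linear} and sends $\LL$ to $\LL$.
\end{proof}

\subsection{Dedekind Sums}
For $z\in\mathcal{O}\cap\QQ(\mu_{p^a})$ with $a\geq1$, put
\[
\tr(z)=p^{1-a}\Tr_{\QQ(\mu_{p^a})/\QQ}(z)\in\ZZ[1/p].
\]
This is independent of $a$, and $\tr(1)=p-1$. We extend $\tr$ to $\mathcal{O}[\LL]$ coefficientwise.

\begin{lem}\label{trace}
The map $\tr$ induces a $\ZZ[\LL]$-linear map $\Lambda\to R_p$.
\end{lem}

\begin{proof}
We use the classical evaluation
\[
\sum_{\xi^N=1,\ \xi\neq1}\frac{1}{(1-\xi)(1-\xi^{-1})}=\frac{N^2-1}{12}.
\]
If $\zeta$ has order $p^a$, subtracting the cases $N=p^a$ and $N=p^{a-1}$ gives
\[
\tr(\eta_\zeta\eta_{1/\zeta})=p^{1-a}\cdot\frac{p^{2a}-p^{2a-2}}{12}=p^{a-1}m.
\]
Hence $\tr(I)\subset(mu^2,u^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
Set $\Theta_p=(1\otimes\tr)\circ\Psi\circ\Vol$. In case (1), the volume is $[Y]$ with the trivial action, and $\Psi$ sends this to $[Y]\otimes1$. In case (2), the volume is the class of a smooth projective variety on which $\hat\mu$ acts through a free action of $\mu_p$. Since $g$ maps to a generator of $\mu_p$, it has no fixed points.
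\end{proof}

\section{Tori and Torsors}\label{tori}

Fix a prime $\ell$. By Dirichlet's theorem, we can choose a prime
\[
p\equiv-1\pmod{12\ell^5}.
\]

\subsection{The Polynomial $\Delta$}
Set $a(z)=\qn{p^2}_z$ and $b(z)=\qn{p}_z^{\,p+1}$. Define $\Delta=c_S-c_T\in\ZZ[z]$, where
\[
c_S(z)=a(z^{\ell^2})\,a(z)^\ell\,b(z^\ell)^{\ell+1},\qquad
c_T(z)=b(z^{\ell^2})\,b(z)^\ell\,a(z^\ell)^{\ell+1}.
\]

\begin{lem}\label{delta}
\begin{enumerate}
\item The coefficient of $z$ in $\Delta$ is $-\ell p$.
\item $\Delta$ vanishes to order exactly two at $z=1$.
\item $\Delta$ does not vanish at any primitive $\ell$th root of unity.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo $z^2$, we have $c_S\equiv1+\ell z$ and $c_T\equiv1+\ell(p+1)z$. This gives (1).

For the rest, put $h=a/b$, so that
\[
\frac{c_S(z)}{c_T(z)}=\frac{h(z^{\ell^2})\,h(z)^\ell}{h(z^\ell)^{\ell+1}}.
\]
The expansion $\log\qn{n}_{e^s}=\log n+\frac{n-1}{2}s+\frac{n^2-1}{24}s^2+O(s^4)$ yields
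\[
\log h(e^s)=(1-p)\log p+\kappa s^2+O(s^4),\qquad\kappa=\frac{(p^2-1)(p^2-p)}{24}.
\]
Therefore
\[
\log\frac{c_S(e^s)}{c_T(e^s)}=\kappa\,\ell(\ell-1)^2(\ell+1)\,s^2+O(s^4),
\]
which proves (2).

Let $\zeta$ be a primitive $\ell$th root of unity. Since $p+1$ is even and divisible by $\ell$, we have $a(\zeta)=1$ and $b(\zeta)=(-\zeta^{-1})^{p+1}=1$. So $c_T(\zeta)\neq0$, and $c_S(\zeta)/c_T(\zeta)=h(1)^{-\ell}=p^{\ell(p-1)}\neq1$.
\end{proof}

From now on, fix an integer $j>\deg\Delta$.

\subsection{Burnside Rings}
Let $B(G)$ denote the Burnside ring of a finite group $G$. The mark of a finite $G$-set at a subgroup is the number of points fixed by that subgroup. Marks are ring homomorphisms $B(G)\to\ZZ$, and together they determine an element of $B(G)$. We apply them to $B(G)[\LL]$ coefficientwise.

For a prime $q$, let $D_q=(\ZZ/q)^2$. Consider the $D_q$-sets
\[
S_q=D_q\sqcup\{q\text{ fixed points}\},\qquad T_q=\coprod_{\lambda}D_q/\lambda,
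\]
where $\lambda$ runs over the $q+1$ subgroups of order $q$. The element $r_q=[S_q]-[T_q]$ has mark $q$ at $D_q$ and mark zero at every proper subgroup. Now form the $D_p\times D_\ell$-sets
\[
S=(S_p\times S_\ell)\sqcup(T_p\times T_\ell),\qquad T=(T_p\times S_\ell)\sqcup(S_p\times T_\ell).
\]
The next lemma is due to Ganz; see \cite[Lemma 2.1]{BL}. We include the short proof.

\begin{lem}\label{ganz}
The $D_p\times D_\ell$-lattices $\ZZ[S]$ and $\ZZ[T]$ are isomorphic.
\end{lem}

\begin{proof}
For a subgroup $\Gamma\subset D_q$, let $e_\Gamma\in\ZZ[1/q][D_q]$ be the averaging idempotent. The elements $e_{D_q}$ and $e_\lambda-e_{D_q}$ are orthogonal idempotents with sum one. Decomposing along them gives $\ZZ[1/q][S_q]\cong\ZZ[1/q][T_q]$.

After clearing denominators, we obtain equivariant maps $\sigma\colon\ZZ[S_p]\to\ZZ[T_p]$ and $\sigma'\colon\ZZ[T_p]\to\ZZ[S_p]$ whose two composites are multiplication by some $p^c$. Likewise, we obtain $\psi,\psi'$ for the prime $\ell$, with composites $\ell^d$. Choose integers $v,w$ with $wp^c+v\ell^d=1$. Letting each map act on its own tensor factor, the matrices
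\[
\begin{pmatrix}\sigma&-v\psi'\\ \psi&w\sigma'\end{pmatrix},\qquad
\begin{pmatrix}w\sigma'&v\psi'\\ -\psi&\sigma\end{pmatrix}
\]
define mutually inverse maps between $\ZZ[S]$ and $\ZZ[T]$.
\end{proof}

We will work with the group
\[
G=P\times Q,\qquad P=D_p,\qquad Q=\ZZ/\ell^j\times\ZZ/\ell.
\]
Every subgroup of $G$ has the form $P'\times Q'$ with $P'\subset P$ and $Q'\subset Q$. For $0\leq i<j$, let $Q_i\subset Q$ be the subgroup $\ell^i(\ZZ/\ell^j)\times\ZZ/\ell$. It has index $\ell^i$. Identify $Q_i/\ell Q_i$ with $D_\ell$, view $S$ and $T$ as $P\times Q_i$-sets, and induce them to $G$-sets $S^i$ and $T^i$. By Lemma \ref{ganz},
\begin{equation}\label{lattices}
\ZZ[S^i]\cong\ZZ[T^i]\qquad\text{as }G\text{-lattices.}
\end{equation}

We regard $r_p$ and $r_\ell$ as elements of $B(G)$ through the surjections $G\to P$ and $G\to Q/\ell Q=D_\ell$. No proper subgroup of $Q$ surjects onto $Q/\ell Q$. So the mark of $r_\ell$ at $P'\times Q'$ is $\ell$ if $Q'=Q$, and zero otherwise.

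\subsection{Anisotropic Quotients}
Let $W$ be a quasi-projective variety over a field $k$, with a free action of $G$. For a quasi-projective $G$-variety $Y$, call $(W\times Y)/G$ the twist of $Y$, and write $\rho(Y)$ for its class in $K_0(\Var_k)$. Then $\rho$ is additive in $Y$. Viewing finite $G$-sets as varieties, we obtain a $\ZZ[\LL]$-linear map
\[
\rho\colon B(G)[\LL]\to K_0(\Var_k),\qquad[G/G']\mapsto[W/G'].
\]

Let $\Omega$ be a finite $G$-set. We attach to it the $G$-torus
\[
\mathbb{T}_\Omega=\prod_{O\in P\backslash\Omega}\mathbb{G}_m^{O}/\mathbb{G}_m,
\]
in which each $\mathbb{G}_m$ is embedded diagonally. Its cocharacter lattice is $\ZZ[\Omega]/\ZZ[\Omega]^P$, so it depends only on the $G$-lattice $\ZZ[\Omega]$.

We also attach to $\Omega$ an element $C_\Omega\in B(G)[\LL]$. Its coefficient of $\LL^n$ is the $G$-set of functions $d\colon P\backslash\Omega\to\ZZ$ with $0\leq d(O)<|O|$ and $\sum_Od(O)=n$. The mark of $C_\Omega$ at $P'\times Q'$ is
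\begin{equation}\label{marks}
\prod_{\omega}\qn{n_\omega}_{\LL^{|\omega|}}.
\end{equation}
Here $\omega$ runs over the $Q'$-orbits on $P\backslash\Omega$, and $n_\omega$ is the common size of the $P$-orbits belonging to $\omega$.

\begin{lem}\label{torus class}
For every $s\in B(G)$, we have $\rho(s\,r_p\times\mathbb{T}_\Omega)=\rho(s\,r_p\,C_\Omega)$.
\end{lem}

\begin{proof}
We compare both sides with the $G$-varieties
\[
Y=\prod_{O\in P\backslash\Omega}\PP(k^O),\qquad Y'=\prod_{O\in P\backslash\Omega}\PP^{|O|-1}.
\]
On $Y$ the group permutes the coordinates. On $Y'$ it only permutes the factors.

The variety $Y$ is toric, with dense torus $\mathbb{T}_\Omega$. Its torus orbits correspond to the subsets of $\Omega$ which meet every $P$-orbit. The only such subset stable under $P$ is $\Omega$ itself. Hence $Y-\mathbb{T}_\Omega$ is a disjoint union of induced varieties $G\times^{G'}Z$ with $P\not\subset G'$. For such $G'$, the sets $S_p$ and $T_p$ have the same marks, so they are isomorphic as $G'$-sets. Therefore
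\[
S_p\times(G\times^{G'}Z)\cong T_p\times(G\times^{G'}Z)
\]
as $G$-varieties, and $\rho(s\,r_p\times\mathbb{T}_\Omega)=\rho(s\,r_p\times Y)$.

Each $G$-orbit on $P\backslash\Omega$ determines a finite \'etale cover $B'$ of $B=W/G$. By descent, the twist of the corresponding factors of $Y$ is the Weil restriction from $B'$ to $B$ of $\PP(\mathcal{V})$, for a vector bundle $\mathcal{V}$ of constant rank on $B'$. For $Y'$ we get the Weil restriction of the trivial projective bundle of the same rank. Vector bundles of constant rank over semilocal rings are free, so $\mathcal{V}$ is trivial over the members of an open cover pulled back from $B$. Thus the twists of $Y$ and $Y'$ are isomorphic Zariski-locally on $B$. This remains true after base change to any cover of $B$, so $\rho(s\,r_p\times Y)=\rho(s\,r_p\times Y')$.

Finally, the standard cell decompositions of the factors cut $Y'$ into affine spaces. These are indexed by the functions $d$ above, and the cell of $d$ has dimension $\sum_Od(O)$. The stabilizer of a cell acts linearly on it. After twisting, the cells become vector bundles over the twists of their index sets. Hence $\rho(s\,r_p\times Y')=\rho(s\,r_p\,C_\Omega)$.
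\end{proof}

\begin{prop}\label{relations}
The polynomial $\Delta_0=\Delta/\ell$ has integer coefficients. The class $x=\rho(r_pr_\ell)$ satisfies
\[
\Delta_0(\LL)\cdot x=0\qquad\text{and}\qquad\Delta(\LL^{\ell^i})\cdot x=0\quad\text{for }0\leq i<j.
\]
\end{prop}

\begin{proof}
By \eqref{lattices}, the $G$-tori $\mathbb{T}_{S^i}$ and $\mathbb{T}_{T^i}$ are isomorphic. Put $\epsilon_i=C_{S^i}-C_{T^i}$. Lemma \ref{torus class} gives
\begin{equation}\label{vanish}
\rho(s\,r_p\,\epsilon_i)=0\qquad\text{for all }s\in B(G).
\end{equation}

The orbits of $S_q$ have sizes $q^2,1,\dots,1$, with $q$ ones. The set $T_q$ has $q+1$ orbits, each of size $q$. Induction from $Q_i$ multiplies the sizes of the $Q$-orbits by $\ell^i$. By \eqref{marks}, the marks of $C_{S^i}$ and $C_{T^i}$ at $P'\times Q$ are therefore $c_S(\LL^{\ell^i})$ and $c_T(\LL^{\ell^i})$. Comparing marks, we find
\[
r_\ell\,\epsilon_i=\Delta(\LL^{\ell^i})\,r_\ell.
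\]
Taking $s=r_\ell$ in \eqref{vanish} proves the second relation.

If $Q'\subset Q$ is a proper subgroup, then $S_\ell\cong T_\ell$ as $Q'$-sets. Hence $S^0\cong T^0$ as $P\times Q'$-sets, and $\epsilon_0$ has mark zero at $P'\times Q'$. It follows that $\ell\epsilon_0=\Delta(\LL)\,r_\ell$. The group $B(G)$ is free on the transitive $G$-sets, and one of them has coefficient one in $r_\ell$. So $\ell$ divides $\Delta$, and $\epsilon_0=\Delta_0(\LL)\,r_\ell$. Taking $s=1$ in \eqref{vanish} proves the first relation.
\end{proof}

By Lemma \ref{delta}(2), all of these polynomials are divisible by $u^2$. Consider the ideals of $\ZZ[\LL]$ given by
\[
J=\Big(\ \Delta_0(\LL)/u^2,\quad\Delta(\LL^{\ell^i})/u^2\ \text{ for }0\leq i<j\ \Big),\qquad\mm=(\ell,u).
\]

\begin{lem}\label{minimal}
No prime ideal strictly contained in $\mm$ contains $J$.
\end{lem}

\begin{proof}
The primes strictly contained in $\mm$ are $(0)$, $(\ell)$, and $(\pi)$ for nonconstant irreducible polynomials $\pi$ with $\ell\mid\pi(1)$. By Lemma \ref{delta}(1), $\Delta_0$ is nonzero modulo $\ell$. This excludes the first two.

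Suppose that $J\subset(\pi)$, and let $z\in\CC$ be a root of $\pi$. We have $z\neq0$ because $\ell\mid\pi(1)$, and $z\neq1$ by Lemma \ref{delta}(2). The $j$ numbers $z^{\ell^i}$ with $0\leq i<j$ are all roots of $\Delta$. Since $j>\deg\Delta$, we must have $z^{\ell^i}=z^{\ell^{i'}}$ for some $i<i'<j$.

Thus $z$ is a root of unity, and $\pi$ is cyclotomic up to sign. The condition $\ell\mid\pi(1)$ forces the order of $z$ to be $\ell^c$ for some $c\geq1$. This order divides $\ell^{i'}-\ell^i$, so $c\leq i$. Then $z^{\ell^{c-1}}$ is a primitive $\ell$th root of unity and a root of $\Delta$. This contradicts Lemma \ref{delta}(3).
\end{proof}

\section{Zero Divisors}

We keep the notation $\ell$, $p$, $G$, $J$ and $\mm$ of Section \ref{tori}.

\subsection{Choice of Torsor}
Write $P=A\times A'$ with $A$ and $A'$ of order $p$, and set $H=A'\times Q$. Thus $G=A\times H$. We will realize $A$ by monodromy and $H$ by a geometric covering.

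There is a smooth complete intersection surface $U$ over $\QQ$ on which $H$ acts freely. This is the construction of Godeaux and Serre \cite[Proposition 15]{Ser}. Take a sum $V$ of copies of the regular representation, so large that the non-free locus in $\PP(V)$ has codimension at least three. Embed $\PP(V)/H$ in a projective space by invariant forms of a common degree, cut it down to a surface with general hyperplanes defined over $\QQ$, and let $U$ be the preimage.

By the Lefschetz theorem, $U_F$ is connected and simply connected. So $U_F/H'$ has fundamental group $H'$ for every subgroup $H'\subset H$. Poincar\'e duality gives
\begin{equation}\label{betti}
\beta(U_F/H')=d(H')\cdot(1+\LL),\qquad\text{where }d(H')=\dim_{\mathbb{F}_\ell}H'/\ell H'.
\end{equation}

Identify $A$ with the Galois group of $\QQ(\mu_p)(t^{1/p})$ over $\QQ(\mu_p)(t)$, and set
\[
W=U\times_\QQ\Spec\QQ(\mu_p)(t^{1/p}).
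\]
We view $W$ as a smooth projective variety over $\QQ(t)$, with a free action of $G$. From now on,
\[
x=\rho(r_pr_\ell)\in K_0(\Var_{\QQ(t)})
\]
is the class attached to this $W$. It is an integer combination of the smooth projective surfaces $W/G'$. We denote its base changes by the same letter. Finally, put
\[
\theta=(\beta\otimes1)\circ\Theta_p\colon K_0(\Var_K)\to R_p.
\]

\begin{prop}\label{value}
We have $\theta(x)=(p-1)^3(\ell-1)(1+\LL)$.
\end{prop}

\begin{proof}
The variety $W_K$ is a disjoint union of $p-1$ copies of $W_0=U_F\times\Spec F((t^{1/p}))$. Each copy is $G$-stable, with $A$ acting through an isomorphism $A\cong\mu_p(F)$. Let $G'$ be a subgroup of $G$. There are two cases.

Suppose first that $A\cap G'$ is trivial. Then $G'$ acts freely on $U_F\times\Spec F[[t^{1/p}]]$, since $H$ acts freely on $U$. The quotient map is \'etale. So the quotient is a regular projective model of $W_0/G'$, and its special fiber is $p$ times a smooth divisor. By Theorem \ref{measure}(2), $\theta[W_0/G']=0$.

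Otherwise $G'=A\times H'$ for some $H'\subset H$, and $W_0/G'=(U_F/H')_K$. By Theorem \ref{measure}(1) and \eqref{betti},
\[
\theta[W_0/G']=(p-1)\,d(H')\,(1+\LL).
\]

The terms of $r_p$ whose stabilizer contains $A$ are $-[P/A]$ and $p[P/P]$. Write $r_\ell=\sum n_{Q'}[Q/Q']$. Since $d(A'\times Q')=d(Q')$, we obtain
\[
\theta(x)=(p-1)^3(1+\LL)\sum_{Q'}n_{Q'}\,d(Q').
\]
The subgroup $\ell Q$ is cyclic and nontrivial, and it has coefficient $1$. The $\ell+1$ maximal subgroups have coefficient $-1$; one of them has $d=2$ and the other $\ell$ are cyclic. The group $Q$ has $d=2$ and coefficient $\ell$. So the sum is $1-(\ell+2)+2\ell=\ell-1$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{variants}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t\in k$ be a uniformizer, and let $F$ be an algebraic closure of the residue field. The Cohen structure theorem gives inclusions
\[
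\QQ(t)\subset k\subset K=F((t)).
\]
Let $y$ be the image of $u^2x$ in $\MM_k$, and let $\Ann(y)\subset\ZZ[\LL]$ be its annihilator. Proposition \ref{relations} says that $J\subset\Ann(y)$.

We claim that $\Ann(y)\subset\mm$. Since $\LL$ is invertible in $R_p$, the map $\theta$ induces a $\ZZ[\LL]$-linear map $\MM_k\to R_p$. By Proposition \ref{value},
\[
\theta\big(f(\LL)\,y\big)=2(p-1)^3(\ell-1)\,f(1)\cdot u^2
\]
for every integer polynomial $f$. The element $u^2\in R_p$ has additive order $m$, and $\ell^5$ divides $m$ by our choice of $p$. On the other hand, $2(p-1)^3(\ell-1)$ is prime to $\ell$ when $\ell$ is odd. When $\ell=2$, we have $p\equiv3\pmod4$, so its $2$-adic valuation is four. Hence $f(\LL)y=0$ implies $\ell\mid f(1)$. This proves the claim.

By Lemma \ref{minimal}, $\mm$ is a minimal prime over $\Ann(y)$. It is therefore an associated prime of the module $\ZZ[\LL]\,y$. So there is $f_0\in\ZZ[\LL]$ such that $f_0y$ has annihilator exactly $\mm$. For $N$ large, the class
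\[
\alpha=\LL^Nf_0\,u^2x\in K_0(\Var_k)
\]
is killed by $\ell$ and by $u$, and it is nonzero in $\MM_k$.

If $f(1)\neq\pm1$, choose a prime $\ell$ dividing $f(1)$. Then $f(\LL)\alpha=f(1)\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variants}]
The map $\theta$ factors through $\Vol$. So for (1), the preceding argument applies to the image of $u^2\Vol(x)$ in $\Kmu[\LL^{-1}]$.

For (2), let $k$ be the function field of a component of $Z$ of positive dimension. It has a discrete valuation which is trivial on the ground field, so Theorem \ref{main} provides a class $\alpha$. This class and the relations $\ell\alpha=u\alpha=0$ involve only finitely many varieties. They therefore spread out over an open subset of $Z$. Extend the resulting class by zero. It is nonzero after inverting $\LL$, because its restriction to $\Spec k$ is $\alpha$.
\end{proof}

\subsection{Applications}
We recall what we need about the graded ring $K_0(\Var_k^{\dim})$. Its part of degree $d$ is the Grothendieck group of varieties of dimension at most $d$. Let $\tau$ and $\LL$ denote the classes of a point and of the affine line in degree one. Setting $\tau=1$ recovers $K_0(\Var_k)$. A homogeneous element maps to zero there exactly when it is killed by a power of $\tau$.

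Let $K_0(\Var_k^{\mathrm{sp}})$ be the subring spanned by smooth proper varieties, each placed in the degree equal to its dimension. It contains
\[
\tau+\LL=[\PP^1],\qquad\tau\LL=[\PP^1\times\PP^1]-[\PP^2].
\]
Burke's structure theorem \cite[Theorem 1.1]{Bur} gives a direct sum decomposition
\begin{equation}\label{burke}
K_0(\Var_k^{\dim})=K_0(\Var_k^{\mathrm{sp}})\oplus\tau\cdot K_0(\Var_k^{\mathrm{sp}}),
\end{equation}
in which $1$ and $\tau$ form a basis over $K_0(\Var_k^{\mathrm{sp}})$.

\begin{proof}[Proof of Theorem \ref{cancel}]
Choose a prime $\ell$ dividing $n+1$, and let $\alpha$ be the class constructed above. Lift $x$ to the same combination $\tilde x$ of surfaces, placed in degree two. Then $\alpha$ lifts to $\tilde\alpha=\Phi\tilde x$ for a homogeneous polynomial $\Phi\in\ZZ[\tau,\LL]$. After multiplying $\Phi$ by a power of $\tau$, we may assume that $\ell\tilde\alpha=(\LL-\tau)\tilde\alpha=0$. It follows that $[\PP^n]\tilde\alpha=(n+1)\tau^n\tilde\alpha=0$.

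Write $\Phi=\Phi_1+\tau\Phi_2$, with $\Phi_1,\Phi_2\in\ZZ[\tau+\LL,\tau\LL]$ homogeneous. The elements $\ell$, $(\LL-\tau)^2$ and $[\PP^n]$ lie in $K_0(\Var_k^{\mathrm{sp}})$ and kill $\tilde\alpha$. By \eqref{burke}, they kill both $\Phi_1\tilde x$ and $\Phi_2\tilde x$. At least one of these two classes is nonzero in $\MM_k$. Let $\gamma$ be its image in $K_0(\Var_k)$.

By construction, $\gamma=[X_0]-[Y_0]$ for smooth projective varieties $X_0$ and $Y_0$ of the same pure dimension. Embed both in a projective space $\PP^N$, with codimension $c\geq2$ chosen so that $\ell\nmid c-1$. Let $X$ and $Y$ be the blow-ups of $\PP^N$ along $X_0$ and $Y_0$. Then
\[
[X]-[Y]=\LL\qn{c-1}\cdot\gamma.
\]
This class is killed by $[\PP^n]$. The module $\ZZ[\LL]\gamma$ is killed by $(\ell,u^2)$, and $\LL\qn{c-1}$ is a unit modulo this ideal. Hence $[X]\neq[Y]$ in $\MM_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{serre}]
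If $X$ has a regular proper model over $F[[t]]$, then $\Ser[X]$ is the class of the smooth locus of the special fiber \cite{LS,Nic}. This locus is empty when the special fiber is $p$ times a divisor. The computation in Proposition \ref{value} therefore gives
\[
\beta(\Ser(x))\equiv2(p-1)^2(\ell-1)\pmod u.
\]

Suppose that $\widetilde{\Ser}$ is a $\ZZ[\LL]$-linear lift. By Proposition \ref{relations}, $\Delta(\LL)$ kills the element $\beta(\widetilde{\Ser}(x))$ of $\QQ[\LL]/(u^3)$. By Lemma \ref{delta}(2), $\Delta(\LL)$ is a unit times $u^2$ in this ring. So $\beta(\widetilde{\Ser}(x))$ is divisible by $u$, which contradicts the congruence above.
\end{proof}

\begin{rmk}
The last proof explains why $\alpha$ exists. The relations of Section \ref{tori} force $u^2x$ to be torsion locally at $\mm$, while $\Theta_p$ shows that it is nonzero there. The two computations are compatible because the coefficient of $u^2$ in $\Delta_0(\LL)$ is a multiple of $(p^2-1)/12$, as the proof of Lemma \ref{delta} shows.
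\end{rmk}

\begin{thebibliography}{99}

\bibitem{BL} E. Becerra and E. Lupercio, \emph{Additive torsion in the Grothendieck ring of varieties}, arXiv:2612.41640.

\bibitem{Bit} F. Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. \textbf{140} (2004), 1011--1032.

\bibitem{Bor} L. Borisov, \emph{The class of the affine line is a zero divisor in the Grothendieck ring}, J. Algebraic Geom. \textbf{27} (2018), 203--209.

\bibitem{Bur} A. Burke, \emph{Involution on the graded Grothendieck ring of varieties and $\mathbb{D}$-singularities}, arXiv preprint, August 2025.

\bibitem{DL} J. Denef and F. Loeser, \emph{Geometry on arc spaces of algebraic varieties}, European Congress of Mathematics, Vol. I (Barcelona, 2000), Birkh\"auser, 2001, 327--348.

\bibitem{Eke} T. Ekedahl, \emph{The Grothendieck group of algebraic stacks}, arXiv:0903.3143.

\bibitem{Gan} Ganz, preprint, cited as [G2] in \cite{BL}.

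\bibitem{HZ} F. Hirzebruch and D. Zagier, \emph{The Atiyah--Singer theorem and elementary number theory}, Publish or Perish, 1974.

\bibitem{KPT} M. Kontsevich, V. Pestun and Yu. Tschinkel, \emph{Equivariant birational geometry and modular symbols}, arXiv:1902.09894.

\bibitem{KT} A. Kresch and Yu. Tschinkel, \emph{Arithmetic properties of equivariant birational types}, arXiv:2012.04146.

\bibitem{LL} M. Larsen and V. Lunts, \emph{Motivic measures and stable birational geometry}, Mosc. Math. J. \textbf{3} (2003), 85--95.

\bibitem{LS} F. Loeser and J. Sebag, \emph{Motivic integration on smooth rigid varieties and invariants of degenerations}, Duke Math. J. \textbf{119} (2003), 315--344.

\bibitem{Nic} J. Nicaise, \emph{A trace formula for varieties over a discretely valued field}, arXiv:0805.1323.

\bibitem{NS} J. Nicaise and E. Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. \textbf{217} (2019), 377--413.

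\bibitem{Poo} B. Poonen, \emph{The Grothendieck ring of varieties is not a domain}, Math. Res. Lett. \textbf{9} (2002), 493--497.

\bibitem{Ser} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

\bibitem{Yas} T. Yasuda, \emph{Motivic Serre invariants modulo the square of $\LL-1$}, arXiv:1612.06945.

\end{thebibliography}

\end{document}
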